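\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\id}{\mathrm{id}}
\title{Matching spheres generate the Fukaya categories of quiver threefolds}
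\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smith embedded the CY$_3$ category of a marked bordered surface into the Fukaya category of a threefold fibred in affine quadrics. We prove that this embedding is an equivalence. For closed surfaces of positive genus, we also remove the hypothesis that there are at least three punctures.
\end{abstract}

\maketitle

\section{Introduction}

An ideal triangulation of a marked bordered surface $(\bS,\bM)$ determines a quiver with potential \cite{LF}, and through it a CY$_3$ triangulated category $\cD(\bS,\bM)$ which does not depend on the triangulation. Smith \cite{Sm} embedded this category in the Fukaya category of a threefold fibred over the surface, and left open the description of the image. This paper shows that the image is the whole Fukaya category.

The ground field $k$ is algebraically closed of characteristic zero. When $\bS$ is closed it is the Novikov field $\Lambda_\bC$, with parameter $q$.

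\subsection{The threefolds}

Let $\phi$ be a meromorphic quadratic differential with simple zeroes on a compact Riemann surface $S$, with associated marked surface $(\bS,\bM)$. Its poles form a set $P$ of double poles (the punctures) and a set $E$ of poles of higher order (the boundary components). Put $\cL=K_S(\sum\lceil \mathrm{ord}(p)/2\rceil p)$, choose a rank two bundle $\cV$ with determinant $\cL$, and let $\cW\subset S^2\cV$ be the elementary modification at $P$ of \cite[\S3.1]{Sm}. The threefold is
\[
Y_\phi=\{\det=\phi\}\subset \cW|_{S\setminus E}.
\]
Near a puncture $w=0$ it has the equation $x^2-wyz=f(w)$, with $f(0)\neq0$, so the fibre over a puncture is a pair of planes. One plane from each such fibre represents the background class $b_0\in H^2(Y_\phi;\bZ_2)$.

The symplectic form $\omega$ is the restriction of a linear K\"ahler form on $\bP=\bP(\cW\oplus\cO)$. We write $\cF(Y_\phi;b_0)$ for the $\bZ$-graded, $b_0$-twisted Fukaya category of closed Lagrangians. As in \cite{Sm}, its objects are exact if $\partial\bS\neq\emptyset$, and strictly unobstructed if $\bS$ is closed.

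A \emph{matching path} is an embedded path $\gamma$ which joins two distinct zeroes and otherwise avoids the zeroes and poles. It defines a Lagrangian \emph{matching sphere} $L_\gamma$. Suppose that the WKB triangulation $T$ of $\phi$ has no self-folded triangles. Each triangle contains one zero, so each interior edge $e$ has a dual matching path, and hence a sphere $L_e$. Let $\cA(T)\subset\cF(Y_\phi;b_0)$ be the full subcategory on these spheres.

\subsection{The result}

\begin{Theorem}\label{Thm:Main}
Suppose that either
\begin{enumerate}
\item $\bS$ is closed, $g(\bS)>0$, and $\bM$ is any non-empty finite set; or
\item $\partial\bS\neq\emptyset$, and $(\bS,\bM)$ is any of the surfaces in \cite[Theorem 1.1(2)]{Sm}.
\end{enumerate}
Then there is a $k$-linear triangulated equivalence
\[
\cD(\bS,\bM)\ \simeq\ \cD\cF(Y_\phi;b_0).
\]
In particular, the right hand side is split-closed.
\end{Theorem}

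Smith's theorem gives a fully faithful functor in case (2), and in case (1) when $|\bM|\geq3$. Essential surjectivity comes from the following statement.

\begin{Theorem}\label{Thm:Generation}
Let $\bS$ have non-empty boundary, or be closed of positive genus. If the WKB triangulation has no self-folded triangles, then every object of $\cF(Y_\phi;b_0)$ is isomorphic to a twisted complex on the spheres $L_e$.
\end{Theorem}

The proof starts from the fact that rotating the phase of $\phi$ acts on Lagrangians by a shift. We fill in this loop of differentials by a holomorphic disc. This expresses a non-zero shift as a product of Dehn twists in matching spheres and one further factor, which is a power of a fibred Dehn twist. The extra factor arises where the residues of the differential vanish. It cannot be discarded in general, since generation fails for the trivial background class \cite[\S5.4]{Sm}. For the class $b_0$, however, the intersection points that it creates cancel in Floer cohomology. Generation then follows from exact triangles and a degree argument. Bordered surfaces are treated by adding marked points to the boundary, and closed surfaces with one or two punctures by passing to a finite cover.

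\subsection{Context}

Section 4.9 of \cite{Sm} outlines, without proof, an approach to showing that the $L_e$ generate all matching spheres. Section 1.3 of \cite{Sm} asks whether matching spheres split-generate the Fukaya category, and conjectures that the embedding exists when $|\bM|=2$. In \cite{Sm2} the image is conjectured, in every rank, to be the subcategory generated by Lagrangian spheres. Theorems \ref{Thm:Main} and \ref{Thm:Generation} settle these questions in rank one. They also show that the spaces of stability conditions computed in \cite{BS} are spaces of stability conditions on the whole Fukaya category.

Generation results for compact Lagrangians are known for plumbings \cite{AS,JKL}. The threefolds of bordered surfaces without punctures are studied in \cite[\S4]{KSW} through Koszul duality with the wrapped category, and we claim no priority in that case. Our argument does not use a wrapped category, and it applies to closed surfaces, where the threefold is not exact.

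For two punctures, the uniqueness of the non-degenerate potential was proved in \cite{GLM}. The same paper shows that uniqueness fails for one puncture, so that case needs additional geometric input.

The idea of deducing split-generation from a relation between Dehn twists and a shift is due to Seidel \cite{SeICM}, \cite[\S5]{SeBook}. The sensitivity of squared Dehn twists to twisted coefficients is studied by Siegel \cite{Si}. Lemma \ref{Lem:Paths} is a variant of results of Qiu and Zhou on braid twist groups \cite{Q,QZ}.

\subsection{Standing assumptions}

Following \cite[Lemmas 2.2 and 3.17]{Sm}, we regard $Y_\phi$ as depending only on $(\bS,\bM)$, and choose $\phi$ to have whichever WKB triangulation is convenient. The linear K\"ahler form is the sum of an area form on $S$ and a multiple of $dd^c\log(1+|v|^2)$, for a Hermitian metric on $\cW$. As in \cite[\S3.7]{Sm}, we take this metric to be induced from $\cV$ outside a sufficiently small neighbourhood $U$ of $P$. Matching spheres for paths avoiding $U$ are then fibred over those paths.

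Section 3.5 of \cite{Sm} also uses forms which are perturbed on a small resolution at infinity. Both theorems hold for those forms too, by a simpler argument given in Section \ref{Sec:Resolved}. Like \cite{Sm}, we do not treat closed surfaces of genus zero; see Section \ref{Sec:Open}.

\section{Background}

\subsection{Quivers with potential}

Let $T$ be a triangulation of a closed surface in which all valencies are at least three. The quiver $Q(T)$ has a $3$-cycle $\sT(f)$ in each face and a cycle $\sC(p)$ around each puncture. For non-zero scalars $\lambda_p$, put
\[
W_\lambda=\sum_f\sT(f)-\sum_p\lambda_p\,\sC(p).
\]
A quiver with potential defines a minimal $A_\infty$-category $\cC(Q,W)$, and $\cD(\bS,\bM)$ is $H^0\Tw\cC(Q(T),W_1)$; see \cite[\S2]{Sm}. Right equivalences and rescalings of the potential do not change $\cC(Q,W)$ up to quasi-isomorphism. A right equivalence is \emph{unitriangular} if it fixes each arrow modulo longer paths. It then induces a \emph{gauge equivalence}, meaning an $A_\infty$-isomorphism whose linear term is the identity.

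Call $T$ \emph{admissible} if it has no loops or self-folded triangles, all its valencies are at least four, and $Q(T)$ has no double arrows. We quote two results.

\begin{Theorem}[{\cite{GLFS}, see \cite[Theorem 2.1]{Sm}}]\label{Thm:GLFS}
Let $T$ be admissible. If $W'$ involves none of the cycles $\sT(f)$ and $\sC(p)$, then $W_\lambda+W'$ is right equivalent to a non-zero multiple of $W_1$.
\end{Theorem}

\begin{Theorem}[{\cite[Lemma 4.5, \S4.8, \S5.1]{Sm}}]\label{Thm:Smith}
Let $T$ be a WKB triangulation without self-folded triangles.
\begin{enumerate}
\item[(a)] The $L_e$ can be graded so that each intersection point of two distinct spheres has degree $1$ or $2$, according to the cyclic order of the paths at the corresponding zero.
\item[(b)] Let $\bS$ be closed of positive genus and $T$ admissible. In the basis given by the intersection points, the minimal model of $\cA(T)$ is gauge equivalent to $\cC(Q(T),W_\lambda+W')$, with every $\lambda_p\neq0$ and with $W'$ as in Theorem \ref{Thm:GLFS}.
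\item[(c)] In case (2) of Theorem \ref{Thm:Main}, and in case (1) when $|\bM|\geq3$, one can choose $T$ so that $H^0\Tw\cA(T)\simeq\cD(\bS,\bM)$.
\end{enumerate}
\end{Theorem}

\subsection{Three algebraic lemmas}

\begin{Lemma}\label{Lem:Simple}
Let $S_1,\dots,S_n$ be objects of a $k$-linear triangulated category, with $\Hom^{<0}(S_i,S_j)=0$ and $\dim\Hom^0(S_i,S_j)=\delta_{ij}$. The triangulated subcategory $\mathcal T$ that they generate is split-closed. Suppose that $R$ is an object with $\dim\Hom^*(R,S_i)=\delta_{in}$. Then any $N\in\mathcal T$ with $\Hom^*(R,N)=0$ is generated by $S_1,\dots,S_{n-1}$.
\end{Lemma}

\begin{proof}
The category $\mathcal T$ has a bounded t-structure whose heart has finite length, with simple objects $S_i$ \cite{KY}. It is therefore split-closed \cite{LC}. On the heart, $\Hom^*(R,-)$ is concentrated in one degree and is exact. So $\dim\Hom^*(R,N)$ counts the composition factors $S_n$ in the cohomology objects of $N$.
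\end{proof}

\begin{Lemma}\label{Lem:Average}
Let a finite group $G$ act on a graded $k$-linear category. If two $G$-invariant minimal $A_\infty$-structures on it are gauge equivalent, then some gauge equivalence between them is $G$-invariant.
\end{Lemma}

\begin{proof}
The gauge equivalences form a torsor over the group $\cU$ of gauge automorphisms of the first structure, compatibly with $G$. Let $\cU_n\subset\cU$ consist of the elements whose terms of orders $2,\dots,n$ vanish. This filtration is complete, and taking logarithms shows that each $\cU_n/\cU_{n+1}$ is a $\mathbb Q$-vector space. If $\Phi$ is invariant modulo $\cU_n$, then $g\mapsto\Phi^{-1}g(\Phi)$ is a cocycle with values in $\cU_n/\cU_{n+1}$, and hence a coboundary. Correcting $\Phi$ by an element of $\cU_n$ makes it invariant modulo $\cU_{n+1}$. The successive corrections converge.
\end{proof}

Let $\Lambda$ be a Novikov field and $\Lambda_0$ its valuation ring.

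\begin{Lemma}\label{Lem:Valuation}
Let $\mathcal K$ be a finitely generated free complex over $\Lambda_0$. If $0<c<\hbar$ and $q^c$ annihilates $H^j(\mathcal K/q^\hbar)$, then $H^j(\mathcal K\otimes\Lambda)=0$.
\end{Lemma}

\begin{proof}
The complex is a direct sum of shifts of $\Lambda_0$ and of two-term complexes $q^a\colon\Lambda_0\to\Lambda_0$. Only summands of the first kind contribute to the cohomology over $\Lambda$. Such a summand in degree $j$ would contribute $\Lambda_0/q^\hbar$ to $H^j(\mathcal K/q^\hbar)$, and $q^c$ does not annihilate this module.
\end{proof}

\subsection{Matching paths}

Write $\sigma_\alpha$ for the half twist in a matching path $\alpha$.

\begin{Lemma}\label{Lem:Paths}
Suppose that the surface is divided into at least three ideal triangles, none self-folded, each containing one zero. Let $\mathcal P$ be a set of isotopy classes of matching paths which contains the dual edges. Assume that $\sigma_\alpha^{\pm1}(\beta)\in\mathcal P$ whenever $\alpha,\beta\in\mathcal P$ meet only at one common endpoint. Then $\mathcal P$ contains every matching path.
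\end{Lemma}

\begin{proof}
Let $\gamma$ join the zeroes of triangles $\Delta_1$ and $\Delta_2$. We use induction on the number $n\geq1$ of times that it crosses the triangulation. If $n=1$, it is a dual edge. In general, take an arc from a third zero $z$ to an interior point of $\gamma$, otherwise disjoint from $\gamma$. Pulling $\gamma$ along this arc breaks it into matching paths $\alpha$ and $\beta$ which meet only at $z$, and $\gamma=\sigma_\alpha^{\pm1}(\beta)$.

If $\gamma$ enters a third triangle, take $z$ and the arc inside that triangle. Then $\alpha$ and $\beta$ have $n$ crossings in total, and each has at least one, so induction applies.

Otherwise $\gamma$ alternates between $\Delta_1$ and $\Delta_2$, and we may assume $n\geq3$. A third triangle $\Delta_3$ is adjacent to one of the two, say $\Delta_1$, along an edge which $\gamma$ does not cross. The initial strand of $\gamma$ is a slit in $\Delta_1$, and does not separate it. Hence there is an arc from the zero of $\Delta_3$ which crosses that edge once and ends on a later strand in $\Delta_1$. Say that $\gamma$ reaches this strand after $j$ crossings, where $2\leq j\leq n-1$. The resulting path from $\Delta_3$ to $\Delta_2$ has $n-j+1<n$ crossings. The path from $\Delta_1$ to $\Delta_3$ has $j+1\leq n$ crossings and enters $\Delta_2$, so the previous paragraph applies to it.
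\end{proof}

\section{Threefolds}\label{Sec:Threefolds}

In this section, closed surfaces have positive genus and at least three punctures. The symbol $\simeq$ denotes Hamiltonian isotopy of closed graded Lagrangians.

\subsection{A pencil}

We arrange that $\cL^2(-P-E)$ is very ample. In the closed case this is automatic, because its degree is $4g-4+|P|\geq2g+1$. In the bordered case, we twist $\cV$ by a large divisor supported on $E$. This changes neither the affine variety $Y_\phi$ nor its exact Fukaya category \cite[\S4b]{SeBias}. We may then also assume that $\phi$, as a section of $\cL^2$, vanishes to order at least four at each point of $E$.

Choose a generic section $\psi$ of $\cL^2$ vanishing on $P\cup E$. By Bertini's theorem, all its zeroes are simple, and it has no zero in $S\setminus E$ in common with $\phi$. Since the linear system separates $1$-jets, Sard's theorem shows that $\psi/\phi$ has non-degenerate critical points away from its poles. Its critical values are non-zero. Put
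\[
\phi_{a,t}=a\psi+t^4\phi,\qquad 0\leq a\ll1,\quad |t|\leq1.
\]
Let $Y_{a,t}$ be the corresponding threefold and $X_{a,t}$ its closure in $\bP$. Thus $Y_{0,1}=Y_\phi$.

Fix a small $a>0$. For $t\neq0$, the threefold $Y_{a,t}$ is singular exactly when $-t^4/a$ is a critical value of $\psi/\phi$. This happens for finitely many $t$, all in the open unit disc, and the singularities are of Lefschetz type. By genericity, none of these values is positive real.

Near a puncture, write $\psi=wg(w)$, where $g(0)\neq0$, and put $\zeta=yz+ag(w)$. The family has the equation
\begin{equation}\label{Eqn:Bott}
x^2-w\zeta=t^4f(w).
\end{equation}
So $Y_{a,0}$ is singular along the curve $\{x=w=\zeta=0\}\cong\bC^*$, near which $(x,w,\zeta,y)$ are coordinates. Let $B$ be the union of these curves over all the punctures. Near $t=0$, our family is the pullback under $t\mapsto t^4$ of a Morse--Bott degeneration with critical set $B$.

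\subsection{Parallel transport}

The form $\omega$, pulled back from $\bP$, defines a symplectic connection on the family.

\begin{Lemma}\label{Lem:Transport}
For fixed small $a>0$, parallel transport is globally defined along paths of regular values of $t$. Transport along a path into a singular value (radial, if that value is $0$) extends to a proper continuous map to the singular fibre. In the closed case, transport from $Y_{0,1}$ to $Y_{a,1}$ is also globally defined.
\end{Lemma}

\begin{proof}
We must show that horizontal paths do not reach $X\setminus Y$. Let $u$ be the linear coordinate which vanishes on the hyperplane at infinity. The hypersurface is $F=0$, where $F=\det-\phi_{a,t}u^2$. In the metric of $\bP$, a horizontal lift has length $|\dot F|/|dF|$.

Near $X\setminus Y$, the quantity $|dF|$ is bounded below except close to the fibres over $P$. There we have
\[
F=x^2-wyz-f_{a,t}(w)u^2,
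\]
where $f_{a,t}=awg+t^4f$. If $t\neq0$, then $\partial_uF=-2f_{a,t}u$ gives $|dF|\gtrsim|u|$, locally uniformly in $(a,t)$.

For $t$ near $0$, it remains to consider points close to the closure of $B$. Normalise the homogeneous coordinates to have unit length. Then $\max(|y|,|z|)$ is bounded below, so the derivatives in $x$, $y$ and $z$ give $|x|,|w|\lesssim|dF|$. On $F=0$ we have
\[
f_{a,t}(0)u^2=x^2+w\,\partial_wF+O(|w|^2).
\]
It follows that $|dF|\gtrsim|t|^2|u|$.

When $t$ varies, $\dot F$ is a multiple of $t^3\phi u^2$, and $\phi$ vanishes on $E$. The horizontal lift therefore has length $O(|u|)$, and its length is also bounded by a multiple of the distance to the fibres over $E$. So the logarithm of the distance to $X\setminus Y$ changes at a bounded rate. Together with the usual local behaviour of transport at Lefschetz and Morse--Bott critical points, this proves the first two claims. When $a$ varies, $\dot F=-\psi u^2$, and the same estimate applies.
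\end{proof}

In the closed case we use this lemma to identify $Y_{a,1}$ with $Y_\phi$, and we write $Y^+=Y_\phi$. In the bordered case we put $Y^+=Y_{a,1}$. Any given compact subset of $Y_\phi$ then embeds exactly in $Y^+$, by parallel transport, once $a$ is small enough.

\subsection{Vanishing cycles}

We take $U$ so small that it contains no zero of $\phi$, and that $\sup_U|\psi/\phi|$ is less than the modulus of every critical value of $\psi/\phi$. Join $t=1$ to the non-zero singular values by a distinguished system of paths. Choose these to avoid the segment $[0,1)$ and the disc $|t|^4\leq a\sup_U|\psi/\phi|$. Along them, the zeroes of $\phi_{a,t}$ avoid $U$.

\begin{Lemma}\label{Lem:Vanishing}
The resulting vanishing cycles $V_1,\dots,V_N\subset Y^+$ are matching spheres, up to Hamiltonian isotopy.
\end{Lemma}

\begin{proof}
Near a singular value, the vanishing cycle is the matching sphere for the short path between the two colliding zeroes \cite[Lemmas 3.18 and 3.19]{Sm}. As the parameters vary, drag this path along by an isotopy which follows the zeroes and avoids $U$. This gives a smooth family of Lagrangian spheres in the fibres. Since $H^1(S^3)=0$, the family agrees with parallel transport up to Hamiltonian isotopy.
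\end{proof}

Let $C\subset Y^+$ be the set of points which are carried into $B$ by transport along $[0,1]$. By Lemma \ref{Lem:Transport} it is closed. The Picard--Lefschetz theory of Morse--Bott degenerations \cite[\S2]{Pe} shows that $C$ is a coisotropic submanifold, fibred over $B$ in two-spheres, and that the monodromy about $t=0$ is $\tau_C^4$, where $\tau_C$ is the fibred Dehn twist. The arguments there are local along the critical set, so by Lemma \ref{Lem:Transport} they apply on any given compact subset of $Y^+$.

By \eqref{Eqn:Bott}, the sphere bundle is trivial. So for any compact subsurface $B_0\subset B$, the part of $C$ over $B_0$ has a symplectic neighbourhood
\begin{equation}\label{Eqn:Product}
D^*_rS^2\times B_0,\qquad\text{on which}\quad\tau_C=\tau\times\id,
\end{equation}
where $\tau$ is the model Dehn twist of $T^*S^2$. Given a closed Lagrangian $L$, we take $B_0$ large and $r$ small, so that $L$ avoids $D_r^*S^2\times\partial B_0$ and $L\cap C$ lies over $B_0$. This defines $\tau_C^{\pm4}(L)$. All twists carry the grading which is trivial away from their supports.

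A leaf of $C$ is homologous to the vanishing sphere $\{x\in\mathbb R,\ \zeta=-\bar w\}$ of a quadric $x^2-w\zeta=s^2$, where $s>0$. This sphere meets each of the planes $\{w=0,\ x=\pm s\}$ once, transversely. Hence
\begin{equation}\label{Eqn:Odd}
\langle b_0,[S^2]\rangle=1.
\end{equation}

\subsection{The relation}

\begin{Proposition}\label{Prop:Relation}
Let $L\subset Y_\phi$ be a closed graded Lagrangian, viewed in $Y^+$ for small $a$. Then
\[
\tau_{V_N}\cdots\tau_{V_1}(L)\ \simeq\ \tau_C^{-4}(L)[\pm4].
\]
\end{Proposition}

\begin{proof}
The monodromy $h$ about the unit circle is the composite of the local monodromies. With our choice of paths, we may order these so that the one about $0$ comes last. It therefore suffices to show that $h(L)\simeq L[\pm4]$.

For $|t|=1$, scalar multiplication by $t^2$ on $\cW$ preserves $\omega$ and takes $Y_{0,1}$ to $Y_{0,t}$. It gives a closed loop of Lagrangians $t^2L\subset Y_{0,t}$. Scalar multiplication is a Hamiltonian action, so every loop in $L$ sweeps out zero area along any part of this family.

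Now transport the whole compact family from $a=0$ to a small $a>0$. The area swept out is still zero, because $\omega$ is closed on the total space. So the family differs from parallel transport around the circle by a Hamiltonian isotopy. This shows that $h(L)$ is Hamiltonian isotopic to $L$.

Gradings are defined by holomorphic volume forms $\kappa_{a,t}$. Each is the residue along $Y_{a,t}$ of a fixed twisted volume form on $\cW|_{S\setminus E}$ divided by $F$. The bundle $\cW$ has rank three and $F$ is quadratic, so multiplication by $t^2$ pulls $\kappa_{0,t}$ back to $t^2\kappa_{0,1}$. The phase thus changes by $4\pi$ around the circle. This is a shift by $\pm4$, and by continuity the same holds for small $a$.
\end{proof}

\section{Floer theory}

\subsection{Objects and small areas}

In the closed case, an object consists of a closed, graded, relatively spin Lagrangian $L$ and a tame almost complex structure $J_L$ which is standard outside a compact set. The Lagrangian bounds no non-constant $J_L$-holomorphic disc and meets no non-constant $J_L$-holomorphic sphere. We do not require the projection to $S$ to be $J_L$-holomorphic; imposing that condition selects a full subcategory.

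Compactly supported graded symplectomorphisms act on objects by transporting all the data, and Hamiltonian isotopies give isomorphic objects. We never need to compare two different choices of $J_L$ on the same Lagrangian. The form $\omega$ vanishes on $\pi_2(Y_\phi)$, since its class is pulled back from $S$. Curves of bounded energy stay in a compact set, by the argument of \cite[Lemma 4.3]{Sm} applied in $\bP$. In the exact case, we sometimes weight curves by their areas. This does not change the ranks of Floer groups.

We use the monotonicity lemma in the following form. Fix a compact region, boundary conditions which are disjoint there, and a compact family of tame almost complex structures on the region. Then there is an $\hbar>0$ such that any non-constant curve meeting a given compact subset of the interior has area at least $\hbar$. The almost complex structure may depend on the point of the domain, and $\hbar$ is independent of the data outside the region.

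\subsection{The exact triangle}

\begin{Lemma}\label{Lem:Triangle}
Let $V$ and $L$ be objects, with $V$ a sphere. There is a morphism $L\to\tau_VL$ whose cone is isomorphic to a finite sum of shifts of $V$.
\end{Lemma}

\begin{proof}
For exact Lagrangians this is \cite[Corollary 17.17]{SeBook}, and we follow the same route. Write $\tau=\tau_V$. The morphism, and the map comparing its cone with a sum of shifts of $V$, are defined by counting polygons and sections of the model Lefschetz fibration with vanishing cycle $V$. The background class extends over that fibration, because it is trivial near $V$. On each boundary arc we use the almost complex structure carried by the corresponding object, so no discs bubble. The construction also requires the analogous morphism $\tau^{-1}V\to V$ to vanish. It does so for degree reasons, since $\tau^{-1}V=V[2]$ as a graded Lagrangian.

It remains to show that the comparison map is a quasi-isomorphism. This means that, for every object $K$, the total complex of
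\[
CF(V,K)\otimes CF(\tau L,V)\longrightarrow CF(\tau L,K)\longrightarrow CF(L,K)
\]
is acyclic. The first map is the product, the second counts sections over a strip, and the total differential includes a null-homotopy of their composite. Seidel's proof \cite[\S3]{SeLES} uses gaps in the action spectrum, which we replace by monotonicity.

Arrange that $K$ and $L$ are transverse, and that they meet a neighbourhood $D_r^*V$ in disjoint unions of cotangent fibres in general position. Take $\tau$ to be supported in $D^*_\epsilon V$, with the model fibration non-negatively curved and trivial outside that set. The total complex is then defined over $\Lambda_0$.

Outside $D^*_{r/3}V$, all the data can be taken independent of $\epsilon$, because $\tau_*J_L=J_L$ there. So there is an $\hbar>0$, independent of $\epsilon$, such that curves of area less than $\hbar$ meet neither $\partial D^*_{r/2}V$ nor a small sphere about any point of $K\cap L$.

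Modulo $q^\hbar$, the complex therefore splits into summands of two kinds. Each point of $K\cap L$ contributes the cone of the identity map, which comes from the constant section. Each pair of fibres $F_x\subset K$ and $F_y\subset L$ contributes the cone of the product
\[
CF(V,F_x)\otimes CF(\tau F_y,V)\longrightarrow CF(\tau F_y,F_x)
\]
in $T^*S^3$. These three groups have rank one, so the product does not depend on the almost complex structure. It is an isomorphism over $\Lambda$ by \cite[\S3]{SeLES}, and the triangles that it counts have area $O(\epsilon)$. For small $\epsilon$, Lemma \ref{Lem:Valuation} now gives acyclicity.
\end{proof}

\subsection{The fibred twist}

The next lemma is the only place where the proof of Theorem \ref{Thm:Generation} uses the choice of background class.

\begin{Lemma}\label{Lem:Local}
Let $F_x$ and $F_y$ be distinct cotangent fibres in $T^*S^2$, and let $b$ be the non-zero class in $H^2(T^*S^2;\bZ_2)$. Then $HF^*(F_x,\tau^{\pm4}F_y;b)=0$.
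\end{Lemma}

\begin{proof}
The two signs are related by duality, so we consider $\tau^4$.

First take the trivial background class, and let $Z$ be the zero-section. Then $\tau Z=Z[-1]$. For suitable gradings there are exact triangles $Z[-j]\to\tau^jF_y\to\tau^{j+1}F_y$. Suppose that $HF^*(F_x,Z)$ lies in degree $m$. By induction on $j$, the group $HF^*(F_x,\tau^jF_y)$ has one generator in each of the degrees $m-1,\dots,m+j-2$. Indeed, $HF^*(F_x,Z[-j])$ lies in degree $m+j$, so it maps to zero. Thus $HF^*(F_x,\tau^4F_y)$ has rank four.

Now move $y$ to the antipode of $x$. The Lagrangians then meet cleanly in two circles, where the geodesic flow defining $\tau^4$ runs for time $\pi$ and $3\pi$ respectively. There is a spectral sequence from the cohomology of these circles to Floer cohomology \cite{Po,FOOO}. Its coefficients are orientation local systems, with holonomies $\pm1$. Since the untwisted rank is four, both untwisted local systems are trivial.

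Each circle bounds one disc in $F_x$ and one in $\tau^4F_y$. Twisting by $b$ multiplies the holonomy by $(-1)^{\langle b,\Sigma\rangle}$, where $\Sigma$ is the sphere formed by these two discs. The first disc projects to the point $x$, and the second covers $S^2$ once or three times. So both twisted holonomies are $-1$. As $2\neq0$ in $k$, the first page of the spectral sequence vanishes.
\end{proof}

\begin{Proposition}\label{Prop:Fibred}
Let $L$ be an object of $\cF(Y^+;b_0)$, and let $L'$ be any object whose underlying graded Lagrangian is $\tau_C^{-4}(L)$. Then $HF^j(L,L')=0$ unless $0\leq j\leq3$.
\end{Proposition}

\begin{proof}
We work in the neighbourhood \eqref{Eqn:Product}. Put $\rho_\epsilon=\tau_\epsilon^{-4}\times\id$, where $\tau_\epsilon$ is supported in $D^*_\epsilon S^2$.

\emph{Step 1: general position.} A Hamiltonian isotopy of $L$ induces one of $L'$, so we may assume that $L$ is transverse to $C$ and in general position. Then $L\cap C$ projects to an immersed closed curve $\ell_L\subset B_0$. Let $K$ be the graph of a small generic exact one-form on $L$, viewed as an object isomorphic to $L$. The points of $K\cap L$ are transverse, avoid $C$, and have degrees between $0$ and $3$. The curves $\ell_K$ and $\ell_L$ cross transversely at finitely many points $m$, none of which is a multiple point of either curve. The leaf over $m$ meets $K$ at one point $x$ and $L$ at one point $y\neq\pm x$.

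We can arrange that, over a small disc $D_m$ about $m$ and after shrinking $r$,
\[
K=F_x\times\ell_K,\qquad L=F_y\times\ell_L.
\]
To see this, take coordinates $(\theta,\xi)$ on $T^*S^2$ centred at $x$, and $(s,s')$ on $B_0$ with $\ell_K=\{s'=0\}$. Near $x$, the Lagrangian $K$ has a generating function $G(\xi,s)$ which vanishes on $\xi=0$ and has a critical point at the origin. Cutting $G$ off near the origin gives a Hamiltonian isotopy to the product form. It changes neither $\ell_K$ nor $K\cap L$. The same applies to $L$.

For small $\epsilon$, the set $K\cap\rho_\epsilon L$ consists of $K\cap L$ together with the points $(F_x\cap\tau_\epsilon^{-4}F_y)\times\{m\}$.

\emph{Step 2: almost complex structures.} Let $Y_1$ be the union of \eqref{Eqn:Product} and a small neighbourhood of $L$. The maps $\rho_\epsilon$ act on $Y_1$. Any two of them differ there by a Hamiltonian diffeomorphism, which we cut off outside $Y_1$ to have compact support. Hence $L'$ is isomorphic to $(\rho_\epsilon L,J_\epsilon)$, where $J_\epsilon=(\rho_\epsilon)_*J$ on $Y_1$ and $J$ is independent of $\epsilon$.

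Choose a tame structure $J^\sharp$ which is a product on \eqref{Eqn:Product}, and fix paths from $J_K$ and from $J$ to $J^\sharp$. Apply $\rho_\epsilon$ to the second path, and extend the result outside $Y_1$. Along these paths, non-constant discs on $K$ and on $\rho_\epsilon L$ have area at least some $\hbar>0$. This follows from monotonicity in fixed neighbourhoods of $K$ and $L$, so $\hbar$ is independent of $\epsilon$.

Continuation maps are therefore defined modulo $q^\hbar$, and are homotopy equivalences. So we may compute $CF(K,\rho_\epsilon L)/q^\hbar$ using a family of structures running from $J^\sharp$ to $(\rho_\epsilon)_*J^\sharp$. On \eqref{Eqn:Product} we take each member to be a product, with a fixed structure on $B_0$, and equal to $J^\sharp$ where $|\xi|\geq r/3$.

\emph{Step 3: strips of small area.} Decrease $\hbar$, independently of $\epsilon$. By monotonicity, a strip of area less than $\hbar$ with an end in $K\cap L$ is constant.

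Let $D'_m\subset D_m$ be a smaller disc. Again by monotonicity, a strip of area less than $\hbar$ does not meet $\{|\xi|=r/2\}\times D'_m$. The part of the strip inside $D^*_{r/2}S^2\times D_m'$ then projects holomorphically to $D'_m$. This projection is proper away from the ends of the strip, and has boundary on $\ell_K\cup\ell_L$. If it were non-constant on some component, it would cover one of the four quadrants. We exclude this by taking $\hbar$ smaller than their areas.

It follows that a strip of area less than $\hbar$ with an end over $m$ lies in $D^*_{r/2}S^2\times\{m\}$. It is regular if it is regular in $T^*S^2$. Conversely, the strips in $T^*S^2$ between points of $F_x\cap\tau_\epsilon^{-4}F_y$ have area $O(\epsilon)$, and so lie in $D^*_{r/2}S^2$.

Modulo $q^\hbar$, the Floer complex is thus the direct sum of the span of $K\cap L$ and the complexes $CF(F_x,\tau_\epsilon^{-4}F_y)$. By \eqref{Eqn:Odd}, the latter carry the signs of the non-trivial background class. They are acyclic over $\Lambda$ by Lemma \ref{Lem:Local}. The actions of their generators differ by $O(\epsilon)$, so multiplication by some $q^{O(\epsilon)}$ is null-homotopic on them. The remaining generators have degrees between $0$ and $3$. For small $\epsilon$, Lemma \ref{Lem:Valuation} gives the result.
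\end{proof}

\subsection{Split-generation in $Y^+$}

\begin{Proposition}\label{Prop:Split}
In the setting of Section \ref{Sec:Threefolds}, let $L$ be an object of $\cF(Y_\phi;b_0)$, viewed in $Y^+$ for small $a$. Take an ideal triangulation of the base of $Y^+$ with one zero in each triangle and no self-folded triangles. Then $L$ is split-generated by the spheres dual to its edges.
\end{Proposition}

\begin{proof}
Let $\mathcal T$ be the triangulated subcategory generated by these spheres. Call a Lagrangian sphere \emph{good} if it underlies some object of $\mathcal T$. This property is invariant under Hamiltonian isotopy. If $V$ and $V'$ are good, then so is $\tau_V^{\pm1}V'$, by Lemma \ref{Lem:Triangle}.

If two matching paths meet only at one common endpoint, then $\tau_{L_\alpha}^{\pm1}L_\beta$ is Hamiltonian isotopic to $L_{\sigma_\alpha^{\pm1}(\beta)}$ \cite[\S16]{SeBook}. Our assumptions guarantee at least three zeroes. So Lemma \ref{Lem:Paths} shows that every matching sphere is good. By Lemma \ref{Lem:Vanishing}, we may equip the $V_i$ with brane data making them objects of $\mathcal T$.

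Composing the morphisms of Lemma \ref{Lem:Triangle}, we obtain
\[
c\colon L\longrightarrow\tau_{V_N}\cdots\tau_{V_1}L,
\]
and the octahedral axiom shows that the cone of $c$ lies in $\mathcal T$. By Proposition \ref{Prop:Relation}, the target is isomorphic to $L'[\pm4]$, for an object $L'$ as in Proposition \ref{Prop:Fibred}. Hence $c\in HF^{\pm4}(L,L')=0$. The cone of the zero map contains $L[1]$ as a summand.
\end{proof}

\subsection{Closed surfaces}

\begin{proof}[Proof of Theorem \ref{Thm:Generation} for closed surfaces]
By Theorem \ref{Thm:Smith}(a) and Lemma \ref{Lem:Simple}, it suffices to prove split-generation. If $|\bM|\geq3$, this is Proposition \ref{Prop:Split}.

Otherwise, choose a finite unramified normal cover of $S$ of degree at least three, with group $G$. This exists because $g>0$. Pulling back all the data gives a covering $p\colon\tilde Y\to Y_\phi$ to which Proposition \ref{Prop:Split} applies. So $p^{-1}L$ is split-generated by the lifts of the $L_e$.

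Use perturbation data pulled back from $Y_\phi$. Since discs lift, there is an $A_\infty$-functor $p^*$ which takes each Lagrangian to its preimage, and each generator to the sum of its lifts. Restrict Yoneda modules along this functor. The module of a lift of $L_e$ becomes that of $L_e$. The module of $p^{-1}L$ becomes $K\mapsto CF(p^{-1}K,p^{-1}L)$. The group $G$ acts on this module, and the invariant part is the Yoneda module of $L$, which is therefore a summand. Restriction is exact, so $L$ is split-generated by the $L_e$.
\end{proof}

\subsection{Bordered surfaces}

\begin{proof}[Proof of Theorem \ref{Thm:Generation} for bordered surfaces]
Choose a Liouville subdomain of $Y_\phi$ containing $L$ and all the $L_e$. It lies over the interior of a compact subsurface $S_0\subset S\setminus E$. We take $S_0$ to contain $P$ and the zeroes of $\phi$, and its complement in $S$ to consist of one disc about each point of $E$. For small $a$, the subdomain embeds exactly in $Y^+$, still lying over $S_0$. Exact embeddings of Liouville domains induce fully faithful functors on Fukaya categories \cite[Lemma 7.5]{SeBook}.

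The additional zeroes of $\phi_{a,1}$ lie outside $S_0$. Near each point of $E$, join them by a chain of matching paths $e_1,\dots,e_n$. The path $e_1$ starts at the zero of a triangle of $T$ and leaves through a side on that boundary component. The other paths lie outside $S_0$. These chains are the new dual edges of a triangulation $T^+$, obtained from $T$ by attaching one triangle after another to the boundary. By Proposition \ref{Prop:Split}, the spheres of $T^+$ split-generate $L$.

Each $e_1$ fills a vacant position in the cyclic order at its initial zero, and the chains create no cycles. The gradings of Theorem \ref{Thm:Smith}(a) therefore extend to $T^+$, with all intersection points again in degrees $1$ and $2$. By Lemma \ref{Lem:Simple}, the spheres of $T^+$ generate $L$.

Now add to $\phi_{a,1}$ a very small section of $\cL^2$ which vanishes on $P$ but nowhere on $E$. This creates one more zero near each point of $E$. As before, the full subcategory on $L$ and the spheres of $T^+$ embeds in the Fukaya category of the new threefold. There we can extend each chain by a further path $e_{n+1}$ outside $S_0$.

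For $j=n,n-1,\dots,1$ in turn, apply Lemma \ref{Lem:Simple} with $R=L_{e_{j+1}}$. This sphere is disjoint from $L$. It meets $L_{e_j}$ transversely in one point, and is disjoint from the other generators which remain at that stage. So $L_{e_j}$ can be omitted. Doing this for every chain leaves only the spheres of $T$. By full faithfulness, they generate $L$ in $\cF(Y_\phi;b_0)$.
\end{proof}

\subsection{One or two punctures}

\begin{Proposition}\label{Prop:Few}
If $\bS$ is closed of positive genus and $|\bM|\leq2$, there is a WKB triangulation $T$ without self-folded triangles such that $H^0\Tw\cA(T)\simeq\cD(\bS,\bM)$.
\end{Proposition}

\begin{proof}
Choose $T$ with all valencies at least six. For one puncture, every triangulation has this property. For two punctures, take a double cover of a once-punctured torus if $g=1$, and cone off the standard $4g$-gon if $g\geq2$.

Make the triangles equilateral. The universal cover is then CAT(0), so the lifted triangulation has no loops or multiple edges. Surface groups are residually finite, so the same holds for the lift $\tilde T$ to some finite normal cover, with group $G$. This triangulation is admissible. Moreover, the cycles $\sT(f)$ and $\sC(p)$ of $Q(\tilde T)$ have no chords: any arrow between two vertices of such a cycle belongs to the cycle.

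Pull back the Floer data and the minimal model of $\cA(T)$. This gives a $G$-invariant minimal model of $\cA(\tilde T)$, with $G$ acting freely on objects and with quotient $\cA(T)$. By Theorem \ref{Thm:Smith}(b), it is gauge equivalent to $\cC(Q(\tilde T),W_\lambda+W')$.

Up to sign, $\lambda_p$ is a coefficient of the higher product of all but one of the arrows of $\sC(p)$. Gauge transformations do not change this coefficient, because $\sC(p)$ has no chords. So $\lambda$ is $G$-invariant.

Theorem \ref{Thm:GLFS} gives an automorphism taking $W_\lambda+W'$ to a multiple of $W_1$. Since there are no double arrows, it is a unitriangular automorphism followed by a rescaling of the arrows. The unitriangular factor thus takes $W_\lambda+W'$ to a linear combination of the $\sT(f)$ and $\sC(p)$. It preserves the coefficients of chordless cycles, so this combination is $W_\lambda$.

Hence the minimal model of $\cA(\tilde T)$ is gauge equivalent to $\cC(Q(\tilde T),W_\lambda)$. Both structures are $G$-invariant. By Lemma \ref{Lem:Average} the equivalence descends, and $\cA(T)$ is quasi-isomorphic to $\cC(Q(T),W_\lambda)$.

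It remains to remove the scalars. Each arrow of $Q(T)$ lies in exactly one $\sT(f)$ and one $\sC(p)$, and the resulting bipartite graph of faces and punctures is connected. Rescaling the arrows can therefore multiply these cycles by any non-zero scalars $r_f$ and $r_p$ satisfying $\prod r_f=\prod r_p$. There are $4g-4+2|\bM|$ faces. So $W_\lambda$ can be rescaled to $cW_1$ whenever
\[
c^{\,4g-4+|\bM|}=\prod_p\lambda_p^{-1}.
\]
The exponent is positive and $k$ is algebraically closed, so such a $c$ exists.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Theorem \ref{Thm:Smith}(c) or Proposition \ref{Prop:Few}, there is a triangulation $T$ with $H^0\Tw\cA(T)\simeq\cD(\bS,\bM)$. By Theorem \ref{Thm:Generation}, this subcategory is the whole of $\cD\cF(Y_\phi;b_0)$. It is split-closed by Lemma \ref{Lem:Simple}.
\end{proof}

\section{Miscellany}

\subsection{Resolved K\"ahler forms}\label{Sec:Resolved}

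For a closed surface, the closure of $Y_\phi$ in $\bP$ has two nodes at infinity over each puncture. Blowing up one plane in each reducible fibre gives a small resolution. Section 3.5 of \cite{Sm} considers the forms $\omega+\delta\varpi$, where $\delta>0$ is small and $\varpi$ is supported over $U$ and positive on the exceptional curves.

\begin{Proposition}
For closed surfaces of positive genus, Theorems \ref{Thm:Main} and \ref{Thm:Generation} also hold for these forms. Theorem \ref{Thm:Generation} then holds for every background class.
\end{Proposition}

\begin{proof}
At each puncture choose $s$ with $s^2=f(0)$, and write $f_{a,t}=t^4s^2+w\,g_{a,t}(w)$. Blow up $\bP$ along the planes $\{w=0,\ x=t^2su\}$, which vary holomorphically with $t$. The proper transform of $X_{a,t}$ is given, for $[\xi:\eta]\in\bP^1$, by
\[
\eta\,(x-t^2su)=\xi w,\qquad \xi\,(x+t^2su)=\eta\,(yz+g_{a,t}u^2).
\]
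Its divisor at infinity $\{u=0\}$ is smooth and independent of $(a,t)$. For $t\neq0$ the complement of this divisor is $Y_{a,t}$.

For $t=0$ and $a>0$, the affine part in the chart $\eta=1$ is $\xi^2w=yz+g_{a,0}(w)$. This is smooth along $w=0$, because $g_{a,0}(0)\neq0$. The other chart is smooth along $\eta=0$. So $t=0$ is now a regular value. The volume forms $\kappa_{a,t}$ extend without zeroes, since the exceptional set has codimension two in the total space.

Extend $\varpi$ to the family as the curvature form of the line bundle dual to the exceptional divisor. We take it to be supported over $U$, and invariant under $(v,t)\mapsto(e^{2i\theta}v,e^{i\theta}t)$. For small $\delta$, the form $\omega+\delta\varpi$ is K\"ahler on the fibres. Adding a fibrewise Hamiltonian term makes the connection tangent to the smooth divisor at infinity, which replaces Lemma \ref{Lem:Transport}. The proof of Proposition \ref{Prop:Relation} now gives
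\[
\tau_{V_N}\cdots\tau_{V_1}(L)\simeq L[\pm4].
\]

Lemma \ref{Lem:Triangle} still applies. Holomorphic spheres may now occur, but they have Chern number zero and are avoided in codimension two, as in \cite[\S3]{SeFlux}. A Floer complex between two objects supported on the same graded Lagrangian can be taken to lie in degrees $0$ to $3$, and this replaces Proposition \ref{Prop:Fibred}. The rest of the proof of generation is unchanged, and it makes no use of the background class.

Finally, for $b_0$ the two polygons which determine $\lambda_p$ have the same sign \cite[Lemma 4.16]{Sm}. So $\lambda_p\neq0$ whatever their areas, and Theorem \ref{Thm:Smith} and Proposition \ref{Prop:Few} apply as before.
\end{proof}

\subsection{No poles}

The method does not require a quiver. For a holomorphic quadratic differential $\phi$ with simple zeroes, consider the threefold $\{q_1^2+q_2^2+q_3^2=\phi\}\subset K_S^{\oplus3}$ of \cite[\S3]{Sm}, with a linear K\"ahler form defined by a metric on $K_S$.

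\begin{Corollary}
If $g(S)\geq3$, the strictly unobstructed Fukaya category of this threefold is split-generated by matching spheres.
\end{Corollary}

\begin{proof}
The bundle $K_S^2$ is very ample, so Section \ref{Sec:Threefolds} applies with $P=E=\emptyset$. There is no fibred twist. The last paragraph of the proof of Proposition \ref{Prop:Split} shows that the $V_i$ split-generate.
\end{proof}

\subsection{Open directions}\label{Sec:Open}

Closed surfaces of genus zero remain open. The geometric relation of Proposition \ref{Prop:Relation} holds for a sphere with at least five punctures, since $\cL^2(-P)$ is then very ample. However, the threefold may contain rational curves, and we do not know that matching spheres are strictly unobstructed. Both the calculation in \cite{Sm} and the Floer theory above would need to be carried out with virtual techniques.

In higher rank \cite{Sm2}, the space of tuples of differentials also carries a weighted scaling action. Extending our argument would require an analogue of Lemma \ref{Lem:Paths} for the vanishing cycles of that family.

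\begin{thebibliography}{99}

\bibitem{AS} M. Abouzaid and I. Smith, \emph{Exact Lagrangians in plumbings}, Geom. Funct. Anal. 22 (2012).

\bibitem{BS} T. Bridgeland and I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{GLFS} C. Geiss, D. Labardini-Fragoso and J. Schr\"oer, \emph{The representation type of Jacobian algebras}, Adv. Math. 290 (2016).

\bibitem{GLM} J. Geuenich, D. Labardini-Fragoso and J. L. Miranda-Olvera, \emph{Quivers with potentials associated to triangulations of closed surfaces with at most two punctures}, arXiv:2008.10168.

\bibitem{JKL} W. Jeong, D. Karabas and S. Lee, \emph{Proper modules over Ginzburg dg algebras and compact Fukaya categories of plumbings}, arXiv:2605.08969.

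\bibitem{KSW} A. Keating, I. Smith and M. Wemyss, \emph{Splitting symplectic monodromy}, arXiv:2601.20438.

\bibitem{KY} S. Koenig and D. Yang, \emph{Silting objects, simple-minded collections, t-structures and co-t-structures for finite-dimensional algebras}, Doc. Math. 19 (2014).

\bibitem{LF} D. Labardini-Fragoso, \emph{Quivers with potentials associated to triangulated surfaces}, Proc. London Math. Soc. 98 (2009).

\bibitem{LC} J. Le and X.-W. Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).

\bibitem{Pe} T. Perutz, \emph{Lagrangian matching invariants for fibred four-manifolds: I}, Geom. Topol. 11 (2007).

\bibitem{Po} M. Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, AMS, 1999.

\bibitem{Q} Y. Qiu, \emph{Decorated marked surfaces: spherical twists versus braid twists}, Math. Ann. 365 (2016).

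\bibitem{QZ} Y. Qiu and Y. Zhou, \emph{Decorated marked surfaces with vortices: cluster braid group vs.\ braid twist group}, arXiv:2511.00438.

\bibitem{SeICM} P. Seidel, \emph{Fukaya categories and deformations}, Proceedings of the ICM, Beijing, 2002.

\bibitem{SeLES} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem{SeBook} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem{SeBias} P. Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006.

\bibitem{SeFlux} P. Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. 137 (2014).

\bibitem{Si} K. Siegel, \emph{Squared Dehn twists and deformed symplectic invariants}, arXiv:1609.08545.

\bibitem{Sm} I. Smith, \emph{Quiver algebras as Fukaya categories}, Geom. Topol. 19 (2015). Numbering follows arXiv:1309.0452.

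\bibitem{Sm2} I. Smith, \emph{Floer theory of higher rank quiver 3-folds}, arXiv:2002.10735.

\end{thebibliography}

\end{document}
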